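\documentclass{amsart}
\usepackage{fullpage,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}

\def\BQ{\mathbb Q}
\def\BC{\mathbb C}
\def\BR{\mathbb R}
\def\BP{\mathbb P}
\def\BE{\mathbb E}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cS{\mathcal S}
\def\cW{\mathcal W}
\def\lam{\lambda}
\def\Per{\mathrm{Per}}
\def\IM{\mathrm{IM}}
\def\dist{\mathrm{dist}}
\def\fsl{\mathfrak{sl}}

\begin{document}

\title{Confined random knots and the colored Jones function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 57K10. Secondary 57K16, 60C05.}
\keywords{Random knots, Frisch--Wasserman--Delbr\"uck conjecture, colored Jones
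function, permanents, weight systems.}

\begin{abstract}
Frisch, Wasserman and Delbr\"uck conjectured that a long random closed curve is
almost certainly knotted. We prove this for two standard models of a curve
confined to a fixed convex body: uniform random polygons and equilateral random
polygons. Every knot type occurs among $n$-gons with probability at most
$\exp(-n^{1/2-o(1)})$. The same bound holds for random petal and grid diagrams,
where the known bound was a negative power of $n$. The proof evaluates the
weight system of the colored Jones function on bundles
of parallel chords, and feeds the answer to a Littlewood--Offord inequality for
Vassiliev invariants.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{History}

In the early sixties, Frisch--Wasserman and Delbr\"uck conjectured that the
probability that a ring polymer is knotted tends to $1$ with its length,
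\cite{FW,De}. For lattice polygons this was proved by Sumners--Whittington and by
Pippenger, \cite{SW,Pi}. For Gaussian and equilateral $n$-gons in free space,
Diao--Pippenger--Sumners and Diao bounded the probability of the unknot by
$\exp(-n^\epsilon)$ for some $\epsilon>0$, \cite{DPS,Di}. These proofs look for a
small ball that meets the curve in a single knotted arc.

When the curve is confined to a fixed container, as DNA is in a viral capsid, a
small knotted arc is typically pierced by many other strands, and the argument
breaks down. Confined polygons have been simulated extensively,
\cite{MW,Mi,ABDKS,DEMZ}; see \cite{EZ} for a survey. To our knowledge, it has
remained open whether their knotting probability tends to $1$.

The closest result is due to Even-Zohar, Hass, Linial and Nowik. In their Petaluma
model \cite{EHLN1}, which also lacks small knotted arcs, they used the Vassiliev
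invariant of order two to show that every knot type has probability
$O(n^{-1/10})$, \cite{EHLN2}. Witte adapted this to grid diagrams, \cite{Wi}.

To go further one wants to use many invariants at once, and this calls for
control of their weight systems in all degrees. Bar-Natan and Garoufalidis
expressed the leading term of the weight system of the colored Jones function as
the permanent of the intersection matrix of a chord diagram, \cite{BG}.
Garoufalidis and Loebl showed that the entire weight system is a permanent, or
equivalently a count of cycles of intersecting chords, graded by the distance from
the leading term, \cite{GL}. We evaluate this weight system on diagrams that consist of large
bundles of parallel chords. There its value depends only on the sizes of the
bundles, and can be summed. The sum is the top-degree part of the colored Jones
function, viewed as a polynomial in independent crossing changes. It turns out
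that this part alone prevents a random knot from having any prescribed type.

The aim of this paper is to prove the conjecture for confined polygons, with a
stretched exponential rate, in Theorems \ref{thm.1} and \ref{thm.2}.

\subsection{Statement of the results}

Fix a compact convex set $B\subset\BR^3$ whose interior contains a closed ball of
radius $1$. We consider four models of an oriented random knot $K_n$. Indices are
taken modulo $n$.

\begin{itemize}
\item[(U)] \emph{Uniform random polygons.} The vertices $X_1,\dots,X_n$ are
independent and uniform in $B$. (By scaling, any convex body is allowed here.)
\item[(E)] \emph{Confined equilateral polygons.} The law of the vertices is
proportional to $\prod_i\delta(|X_{i+1}-X_i|-1)\,dX_1\cdots dX_n$ on $B^n$.
\item[(P)] \emph{Petal diagrams.} Here $n$ is odd and $z_1,\dots,z_n$ are
independent and uniform in $[0,1]$. Put $\zeta=-\exp(\pi\sqrt{-1}/n)$. The $i$-th
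strand is the segment from $(-\zeta^i,z_i)$ to $(\zeta^i,z_i)$ in $\BC\times\BR$.
It is joined to the next strand by the shortest arc on the unit cylinder.
\item[(G)] \emph{Grid diagrams.} Take independent uniform points $z_1,\dots,z_n$
on a segment of an axis, and independent uniform angles $\phi_1,\dots,\phi_n$.
Join $z_i$ to $z_{i+1}$ by a semicircle in the half-plane of angle $\phi_i$. This
is the arc presentation of a uniformly random $n\times n$ grid diagram of a knot,
\cite{Cr}.
\end{itemize}

Throughout, $c$ and $C$ denote positive constants that depend only on the model,
including $B$, and may change from line to line.

\begin{theorem}
\label{thm.1}
In each of the four models, for all large $n$ and every knot type $K$,
$$
\BP(K_n=K)\le\exp\left(-c\,\frac{\sqrt n}{(\log n)^{16}}\right).
$$
\end{theorem}

The knottedness is already visible to the classical polynomials. Let $\Delta$, $V$
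and $J$ denote the Alexander polynomial, the Jones polynomial and the colored Jones
function.

\begin{theorem}
\label{thm.2}
In each of the four models, for all large $n$ and every knot $K$,
\begin{align*}
\BP\bigl(\Delta(K_n)=\Delta(K)\bigr)&\le\exp(-cn^{1/6}),\\
\BP\bigl(V(K_n)=V(K)\bigr)&\le\exp(-cn^{1/6}),\\
\BP\bigl(J(K_n)=J(K)\bigr)&\le\exp(-cn^{1/4}).
\end{align*}
\end{theorem}

\begin{corollary}
\label{cor.1}
The Frisch--Wasserman--Delbr\"uck conjecture holds in all four models. Moreover,
with probability at least $1-\exp(-n^{1/2-o(1)})$, the crossing number of $K_n$ is
at least $c\sqrt n/(\log n)^{16}$.
\end{corollary}

\begin{corollary}
\label{cor.2}
For large $n$, the probability that $K_n$ is isotopic to its mirror image, with
either orientation, is at most $\exp(-cn^{1/4})$.
\end{corollary}

Simulations suggest that the probability of the unknot decays at least
exponentially in $n$. We do not prove this sharper statement.

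\subsection{Plan of the proof}

In Section \ref{sec.review} we compute weight systems on bundles of chords, and
reduce Theorems \ref{thm.1} and \ref{thm.2} to Theorem \ref{thm.3}, which concerns
arbitrary Vassiliev invariants. Section \ref{sec.count} proves a version of Theorem
\ref{thm.3} for random resolutions of a singular knot, by commutative algebra. In
Section \ref{sec.convert} we convert a random knot into such a resolution, under
three axioms, and Section \ref{sec.models} checks the axioms in the four models.
The corollaries are proved in Section \ref{sec.cor}.

\subsection{Acknowledgement}

Besides \cite{BG} and the facts quoted from \cite{GL}, we have borrowed the following ideas. Combining independent
crossing changes with an inequality of Littlewood--Offord type comes from
\cite{EHLN2}. Lemma \ref{lem.zeros} is the Hilbert function method, as in
Smolensky \cite{Sm}. The dimension count in Lemma \ref{lem.ci} goes back to Birch
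\cite{Bi}. The use of $\fsl_2$ on the Boolean cube follows Stanley \cite{St}. The
supply of invariants needed for the exponent $1/2$ is due to Dasbach \cite{Da}.

\tableofcontents

\section{Weight systems on bundles of chords}
\label{sec.review}

This section derives Theorems \ref{thm.1} and \ref{thm.2} from Theorem \ref{thm.3}
below. We refer to \cite{BN} for Vassiliev invariants. They take values in $\BQ$,
and an invariant \emph{of order $d$} is one that vanishes on knots with more than
$d$ double points. Chord diagrams are drawn on an oriented line. A weight system of
positive degree is \emph{primitive} if it vanishes on every concatenation of two
nonempty diagrams. An invariant that is additive under connected sum has a
primitive weight system.

\subsection{Symbols}

Let $E$ be a diagram with $r$ chords. For $\mathbf m=(m_1,\dots,m_r)$, let
$E(\mathbf m)$ be obtained by replacing the $j$-th chord with a \emph{bundle} of
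$m_j\ge0$ parallel, mutually disjoint chords. We write $E[M]$ for $E(M,\dots,M)$.

\begin{definition}
Let $v$ be an invariant of order $d$ with weight system $w$. Its \emph{symbol} on
$E$ is the homogeneous polynomial
$$
\Phi_E(v)=\sum_{m_1+\dots+m_r=d}w(E(\mathbf m))\,
\frac{u_1^{m_1}\cdots u_r^{m_r}}{m_1!\cdots m_r!}.
$$
Invariants $v_1,\dots,v_k$ of positive orders, not necessarily equal, are
\emph{independent on $E$} if their weight systems are primitive and their symbols
on $E$ are linearly independent.
\end{definition}

\begin{theorem}
\label{thm.3}
In each of the four models, the following holds for all large $n$. Let $E$ have $r$
chords, and let $v_1,\dots,v_k$ be independent on $E$ and of orders at most $d$. If
$kr^3d^2\le c\sqrt n$, then for all $\alpha_1,\dots,\alpha_k\in\BQ$,
$$
\BP\bigl(v_s(K_n)=\alpha_s\text{ for all }s\bigr)\le2e^{-k}.
$$
\end{theorem}

Here is the meaning of the symbol. Take a singular knot with chord diagram $D$.
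Given $x_a\in\{0,1\}$ for each chord $a$, let $K_x$ be the knot in which the double
point $a$ is resolved positively if $x_a=1$ and negatively otherwise. The function
$x\mapsto v(K_x)$ is a multilinear polynomial. By M\"obius inversion, its
coefficient of $x_S=\prod_{a\in S}x_a$ is the value of $v$ on the singular knot
that keeps the double points in $S$ and resolves the others negatively. Hence it
has degree at most $d$, and its part of degree $d$ is
\begin{equation}
\label{eq.top}
\bar v=\sum_{|S|=d}w(D_S)\,x_S,
\end{equation}
where $D_S$ is the subdiagram formed by $S$. We regard $\bar v$ as an element of
the graded ring
$$
R=\BC[x_a]/(x_a^2),
$$
in which $\overline{vv'}=\bar v\,\bar v'$.

Suppose that $D=E[M]$, and let $u_j\in R$ be the sum of the variables of the $j$-th
bundle. Then $u_j^m/m!$ is the sum of $x_S$ over the $m$-element subsets $S$ of
that bundle. It follows that
\begin{equation}
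\label{eq.symbol}
\bar v=\Phi_E(v)(u_1,\dots,u_r).
\end{equation}
For large $M$, the monomials in the $u_j$ of a given degree are linearly
independent in $R$. Therefore $\Phi_E(vv')=\Phi_E(v)\Phi_E(v')$.

\subsection{Two crossing bundles}

Normalize $J\in\BQ[\lam][[h]]$ to be $1$ on the unknot, with zero framing, $\lam$
being the highest weight of the color. We use the following facts from
\cite{BG,GL}. The coefficient of $h^d$ is an invariant of order $d$. Its weight
system $W_J$ is obtained by placing $\sum_i\xi_i\otimes\xi_i-\Omega$ on each chord
and multiplying along the line. Here $(\xi_i)$ is an orthonormal basis of $\fsl_2$
for the trace form, and $\Omega=\sum_i\xi_i^2$ acts by $\lam(\lam+2)/2$. If $D$ has
$d$ chords, then $W_J(D)$ has degree at most $d$ in $\lam$, and
\begin{equation}
\label{eq.per}
[\lam^d]\,W_J(D)=\Per(\IM(D)),
\end{equation}
where $\IM(D)_{ij}$ is $\mathrm{sign}(i-j)$ if the chords $i$ and $j$ cross, and
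$0$ otherwise. The coefficients of $h^d\lam^d$ in $J$ are determined by $\Delta$,
and $\lam=1$ gives $V$.

Since $J$ is multiplicative under connected sum, the invariants $v_{d,j}$ defined
by $\log J=\sum v_{d,j}h^d\lam^j$ are additive and of order $d$. Let $X$ be the
diagram with two crossing chords, and put
$$
\cW=\sum_{a,b\ge0}W_J(X(a,b))\,\frac{u_1^au_2^b}{a!\,b!}.
$$
Symbols are multiplicative, so
\begin{equation}
\label{eq.log}
\log\cW=\sum_{d,j}\Phi_X(v_{d,j})\,\lam^j.
\end{equation}

\begin{lemma}
\label{lem.jones}
Each of the following families is independent on $X$:
\begin{itemize}
\item[(a)] the invariants $v_{2b,2b}$ for $b\ge1$;
\item[(b)] the invariants $\sum_jv_{d,j}$ for $d\ge2$;
\item[(c)] the invariants $v_{d,2b}$ for $1\le b\le d/2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The matrix $\IM(X(a,b))$ has zero diagonal blocks of sizes $a$ and $b$, and
off-diagonal blocks filled with $-1$ and $+1$. Its permanent is $(-1)^b(b!)^2$ if
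$a=b$, and $0$ otherwise. By \eqref{eq.per}, the terms of $\cW$ whose degree in
$\lam$ equals their degree in $u$ add up to $1/(1+\lam^2u_1u_2)$. All other terms
have smaller degree in $\lam$. Thus \eqref{eq.log} gives
$\Phi_X(v_{2b,2b})=(-u_1u_2)^b/b$.

(b) A chord of the first bundle acts on the element $\psi\in U(\fsl_2)$ that it
encloses by
$$
\cD\psi=\sum_i\xi_i\psi\xi_i-\Omega\psi=-\tfrac12\sum_i[\xi_i,[\xi_i,\psi]].
$$
Consequently,
\begin{equation}
\label{eq.X}
W_J(X(a,b))=\sum_{l=0}^b\binom bl(-\Omega)^{b-l}\sum_{i_1,\dots,i_l}
\cD^a(\xi_{i_1}\cdots\xi_{i_l})\,\xi_{i_l}\cdots\xi_{i_1}.
\end{equation}
We have $\cD1=0$ and $\cD\xi_i=-2\xi_i$. So $\cW=1$ at $u_2=0$, and for $a\ge1$ the
coefficient of $u_1^au_2$ in $\log\cW$ is $(-2)^a\Omega/a!$. This is nonzero at
$\lam=1$. The symbols in (b) are therefore nonzero, and they have distinct degrees.

(c) The element \eqref{eq.X} is central and has degree at most $2b$ in the
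Poincar\'e--Birkhoff--Witt filtration. Hence it is a polynomial in $\Omega$ of
degree at most $b$. We compute its coefficient of $\Omega^b$ in the symmetric
algebra, restricted to the sphere $\Omega=1$. There $\cD$ becomes the spherical
Laplacian, with eigenvalues $-l(l+1)$. Fix a point $p$ of the sphere and let
$z=\xi\cdot p-1$. By \eqref{eq.X} and the binomial theorem, the coefficient is the
value of $\cD^az^b$ at $z=0$. The Laplacian of a function of $z$ is given by
$-z(z+2)\partial_z^2-2(z+1)\partial_z$, so
$$
-\cD z^b=2b^2z^{b-1}+b(b+1)z^b.
$$
It follows that the numbers $\omega_{a,b}=(-1)^a[\lam^{2b}]\,W_J(X(a,b))$ count
weighted walks of length $a$ from $b$ down to $0$:
$$
\omega_{0,b}=\delta_{b,0},\qquad
\omega_{a+1,b}=b^2\omega_{a,b-1}+b(b+1)\omega_{a,b}.
$$
Put $F=\sum\omega_{a,b}t^ay^b/(a!\,b!)$ and $\vartheta=y\partial_y$. The recursion
says that $\partial_tF=y(\vartheta+1)F+\vartheta(\vartheta+1)F$. Hence
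$G=\log F=\sum G_{a,b}t^ay^b$ vanishes at $t=0$ and satisfies
\begin{equation}
\label{eq.G}
\partial_tG=y+y\vartheta G+\vartheta G+\vartheta^2G+(\vartheta G)^2.
\end{equation}
By induction on $a$, all $G_{a,b}$ are nonnegative. Moreover $G_{1,1}=1$ and
$(a+1)G_{a+1,b}\ge(b-1)G_{a,b-1}+bG_{a,b}$. So $G_{a,b}>0$ for $1\le b\le a$.

Every monomial $\lam^ju_1^au_2^b$ of $\cW$ has $j\le2b$, and those with $j=2b$ add
up to $F(-u_1,\lam^2u_2)$. Taking logarithms, we see that $\Phi_X(v_{d,2b})$ is
divisible by $u_2^b$, and that its coefficient of $u_1^{d-b}u_2^b$ is
$\pm G_{d-b,b}$. This is nonzero for $1\le b\le d/2$. Thus the symbols in (c) have
distinct lowest monomials.
\end{proof}

\begin{example}
Equation \eqref{eq.G} gives
$$
G=ty+t^2\bigl(y+\tfrac12y^2\bigr)
+t^3\bigl(\tfrac23y+\tfrac53y^2+\tfrac13y^3\bigr)+\cdots.
$$
The terms $(ty)^b/b$ agree with the permanents in part (a). The remaining terms
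come from below the diagonal of $J$.
\end{example}

\subsection{Proof of Theorems \ref{thm.1} and \ref{thm.2}}

For Theorem \ref{thm.2}, apply Theorem \ref{thm.3} with $E=X$. The three families
of Lemma \ref{lem.jones} are determined by $\Delta$, $V$ and $J$, respectively.
They have $\lfloor d/2\rfloor$, $d-1$ and $\lfloor d^2/4\rfloor$ members of order
at most $d$. The hypothesis $8kd^2\le c\sqrt n$ allows $d$ to be a small multiple
of $n^{1/6}$ in the first two cases, and of $n^{1/8}$ in the third. This gives the
stated bounds.

For Theorem \ref{thm.1}, we use Dasbach's theorem \cite{Da}: for every
$\gamma<\pi\sqrt{2/3}$ and all large $d$, the space of primitive weight systems of
degree $d$ has dimension at least $\exp(\gamma\sqrt d)$. By Kontsevich's theorem
\cite{BN}, each of them is the weight system of an invariant. Let
$d=\lceil(\log n)^2\rceil$, so that the dimension is at least $n$.

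Choose $2d$ disjoint intervals on the line, and let $E$ have one chord between each
pair of them. Then $E$ has $r\le2d^2$ chords, and every diagram with $d$ chords is
a subdiagram of $E$. A weight system of degree $d$ is therefore determined by its
symbol on $E$. So for any $k\le n$ there are $k$ invariants of order $d$ that are
independent on $E$. Apply Theorem \ref{thm.3} with
$k=\lfloor c\sqrt n/(8d^8)\rfloor$. \qed

\section{Counting resolutions of a singular knot}
\label{sec.count}

In this section we prove the following inequality of Littlewood--Offord type. It
makes no assumption on the singular knot beyond its chord diagram.

\begin{theorem}
\label{thm.4}
Let $E$ have $r$ chords, and let $v_1,\dots,v_k$ be independent on $E$ and of
orders at most $d$. Consider a singular knot whose chord diagram is the
concatenation of $2k$ copies of $E[M]$. For a uniformly random resolution $K_x$ and
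all $\alpha_1,\dots,\alpha_k\in\BQ$,
$$
\BP\bigl(v_s(K_x)=\alpha_s\text{ for all }s\bigr)
\le\left(\frac{2erd}{\sqrt M}\right)^k.
$$
\end{theorem}

We first discard all terms of lower degree.

\begin{lemma}
\label{lem.zeros}
The number of $x$ with $v_s(K_x)=\alpha_s$ for all $s$ is at most
$\dim R/(\bar v_1,\dots,\bar v_k)$.
\end{lemma}

\begin{proof}
Filter the algebra of complex functions on this finite set by polynomial degree.
The associated graded algebra has dimension equal to the size of the set, and is
generated by the $x_a$. The relations $x_a^2=x_a$ and $v_s(K_x)=\alpha_s$ become
$x_a^2=0$ and $\bar v_s=0$ in it. Hence it is a quotient of
$R/(\bar v_1,\dots,\bar v_k)$.
\end{proof}

There are $Q=2kr$ bundles. Let $u=(u_1,\dots,u_Q)$ be their sums, and let $u^{(i)}$
be the $r$ sums that belong to the $i$-th copy of $E[M]$. If $S$ meets two
different copies, then $D_S$ is a nontrivial concatenation. By primitivity,
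\eqref{eq.top} and \eqref{eq.symbol}, we get $\bar v_s=g_s(u)$, where
$$
g_s(u)=\sum_{i=1}^{2k}\Phi_E(v_s)(u^{(i)}).
$$
In the next two lemmas we treat the $u_j$ as indeterminates.

\begin{lemma}
\label{lem.ci}
Every irreducible component of $\{g_1=\dots=g_k=0\}\subset\BC^Q$ has dimension
$Q-k$.
\end{lemma}

\begin{proof}
Every component has dimension at least $Q-k$. On a component of larger dimension,
the differentials $dg_s$ are linearly dependent at every point, by the implicit
function theorem. So it suffices to bound the dimension of the locus where they are
dependent.

For $\beta\in\BC^k-\{0\}$, the polynomial $\sum_s\beta_s\Phi_E(v_s)$ is nonzero and
has no constant term. Its critical set in $\BC^r$ therefore has dimension at most
$r-1$. The critical set of $\sum_s\beta_sg_s$ is the product of $2k$ copies of that
set, and has dimension at most $Q-2k$. Letting $\beta$ range over projective
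$(k-1)$-space, we find that the locus has dimension at most $Q-k-1$.
\end{proof}

\begin{lemma}
\label{lem.bezout}
For all positive integers $q_1,\dots,q_Q$,
$$
\dim\BC[u]/(g_1,\dots,g_k,u_1^{q_1},\dots,u_Q^{q_Q})
\le d^k\sum_{|I|=k}\ \prod_{j\notin I}q_j,
$$
where $I$ ranges over subsets of $\{1,\dots,Q\}$.
\end{lemma}

\begin{proof}
Renumber the variables so that $q_1\ge\dots\ge q_Q$. For $j=1,\dots,Q-k$ we choose
$$
h_j=u_j^{q_j}+\sum_{l>j}c_{jl}\,u_l^{q_j}
$$
so that the common zero set of $g_1,\dots,g_k,h_1,\dots,h_j$ has pure dimension
$Q-k-j$. Lemma \ref{lem.ci} is the case $j=0$. Suppose that $h_1,\dots,h_{j-1}$
have been chosen. By their triangular form, the only common zero of
$h_1,\dots,h_{j-1},u_j,\dots,u_Q$ is the origin. The components of the previous
zero set have positive dimension, so on each of them some $u_l$ with $l\ge j$ does
not vanish identically. For generic $c_{jl}$, the polynomial $h_j$ then vanishes
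identically on none of them, as required.

The $Q$ homogeneous polynomials $g_1,\dots,g_k,h_1,\dots,h_{Q-k}$ have the origin
as their only common zero. By B\'ezout's theorem, the quotient by them has
dimension equal to the product of their degrees, which is at most
$d^kq_1\cdots q_{Q-k}$. Finally, each $h_j$ lies in the ideal
$(u_1^{q_1},\dots,u_Q^{q_Q})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.4}]
The ring $R$ is the tensor product of $Q$ rings, one for each bundle. The $j$-th
factor is $(\BC^2)^{\otimes M}$, and multiplication by $u_j$ is the raising
operator of $\fsl_2$ on it. As a $\BC[u_j]$-module, it is thus a direct sum of
modules $\BC[u_j]/(u_j^q)$, one for each irreducible summand. The sizes $q$ add up
to $2^M$, and the number of summands is
$$
N=\binom M{\lfloor M/2\rfloor}\le\frac{2^M}{\sqrt M}.
$$
Choosing one summand for each bundle decomposes $R$ into $\BC[u]$-modules of the
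form $\BC[u]/(u_1^{q_1},\dots,u_Q^{q_Q})$. Apply Lemma \ref{lem.bezout} to each of
them and add. This gives
$$
\dim R/(\bar v_1,\dots,\bar v_k)\le d^k\binom Qk N^k\,2^{M(Q-k)}
\le2^{MQ}\binom Qk\left(\frac d{\sqrt M}\right)^k.
$$
There are $2^{MQ}$ resolutions, and $\binom Qk\le(eQ/k)^k=(2er)^k$. Lemma
\ref{lem.zeros} completes the proof.
\end{proof}

\section{Converting to singular knots}
\label{sec.convert}

To apply Theorem \ref{thm.4}, we must find independent crossing changes in $K_n$
with a prescribed chord diagram. In the next definition, $\cH_{bb'}$ should be read
as ``a small move of arc $b$ hits arc $b'$'', and $\cS_{bb'o}$ as ``arc $o$ gets in
the way of that move''.

\begin{definition}
\label{def.switch}
A model is \emph{switchable} if there is a constant $C\ge1$ such that the following
holds for all large $n$ and all integers $1/\eta\ge n$, possibly after conditioning
on some auxiliary data, and uniformly in those data.

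The knot $K_n$ is a function of independent random variables $Y_1,\dots,Y_m$, where
$n/C\le m\le n$, and its parameter circle is divided into consecutive arcs
$1,\dots,m$. For $b<b'$ and $1\le o\le m$ there are events $\cH_{bb'}$, depending on
$Y_b,Y_{b'}$, and $\cS_{bb'o}$, depending on $Y_b,Y_{b'},Y_o$. Call $(b,b')$
\emph{clean} if $\cH_{bb'}$ occurs and no $\cS_{bb'o}$ does. We require:
\begin{itemize}
\item[(S1)] $\BP(\cH_{bb'})\ge\eta/C$, while $\BP(\cH_{bb'}\mid Y_b)$ and
$\BP(\cH_{bb'}\mid Y_{b'})$ are at most $C\eta$.
\item[(S2)] $\BP(\cH_{bb'}\cap\cS_{bb'o}\mid Y_o)\le C\eta^2$ if $o\notin\{b,b'\}$,
and $\BP(\cH_{bb'}\cap\cS_{bb'o})\le C\eta^{3/2}$ if $o\in\{b,b'\}$.
\item[(S3)] Suppose that a family of disjoint clean pairs is selected, as a
function of these events. Then there is a $\sigma$-field containing all the events,
given which $K_n$ is a uniformly random resolution of a singular knot. This
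singular knot has one double point for each selected pair $(b,b')$, between arcs
$b$ and $b'$.
\end{itemize}
\end{definition}

We show in Section \ref{sec.models} that the four models are switchable.

\begin{theorem}
\label{thm.5}
For a switchable model there is $\kappa>0$ with the following property for all
large $n$. For every diagram $D$ with at most $\kappa\sqrt n$ chords, there are a
$\sigma$-field $\cG$ and a $\cG$-measurable set $Z$ of chords of $D$ such that:
\begin{itemize}
\item[(a)] $\BP(Z_0\subset Z)\le8^{-|Z_0|}$ for every set of chords $Z_0$;
\item[(b)] given $\cG$, the knot $K_n$ is a uniformly random resolution of a
singular knot with chord diagram $D-Z$.
\end{itemize}
\end{theorem}

\begin{proof}
We condition on the auxiliary data throughout, and keep the constant $C$ of
Definition \ref{def.switch} fixed. Put
$$
\gamma=2^{-10},\qquad\Lambda=2C/\gamma,\qquad\eta=1/(Hn),\qquad
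\tau=\bigl\lceil\sqrt{\Lambda/\eta}\,\bigr\rceil,
$$
where $H$ is a large integer to be fixed below. For large $n$ we have
$\Lambda\le\tau^2\eta\le2\Lambda$ and $2C\tau\eta\le1$. If $\kappa$ is small in
terms of $H$, we can assign disjoint intervals of $\tau$ indices in $\{1,\dots,m\}$
to the endpoints of $D$, in their order. Let $I_a$ and $I_a'$ be the intervals of
the left and right endpoints of the chord $a$.

Call $a$ \emph{empty} if no $\cH_{bb'}$ with $(b,b')\in I_a\times I'_a$ occurs, and
\emph{spoiled} if some $\cH_{bb'}\cap\cS_{bb'o}$ with $(b,b')\in I_a\times I_a'$
occurs. Let $Z$ be the set of chords that are empty or spoiled. For every other
chord, select the first clean pair in $I_a\times I_a'$. Then (b) follows from (S3).
It remains to prove (a).

{\bf Step 1: empty chords.} Let $N_a$ count the events $\cH_{bb'}$ that occur in
$I_a\times I'_a$. By (S1), $\BE N_a\ge\Lambda/C$. Events with disjoint index pairs
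are independent. If two different events share an index, conditioning on the shared
variable shows that their intersection has probability at most $C\eta$ times that
of the first. Hence
$$
\mathrm{Var}\,N_a\le(1+2C\tau\eta)\,\BE N_a\le2\,\BE N_a.
$$
Chebyshev's inequality gives $\BP(N_a=0)\le2C/\Lambda=\gamma$. The $N_a$ are
independent, so $z$ given chords are all empty with probability at most $\gamma^z$.

{\bf Step 2: spoiled chords.} Suppose that $z$ given chords are all spoiled, and
pick a triple $(b_a,b_a',o_a)$ that witnesses this for each. Draw an arrow from $a$
to $a'\ne a$ if $o_a\in\{b_{a'},b'_{a'}\}$. At most one arrow leaves each chord, so
the resulting graph is $3$-colorable. Hence there is a subset $Z_1$ of at least
$z/3$ chords with no arrows between them.

Now fix $Z_1$ and the pairs $(b_a,b'_a)$ for $a\in Z_1$, and let $O$ be the set of
indices outside these pairs. For each $a\in Z_1$, the event $\cH_{b_ab_a'}$ must
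occur together with some $\cS_{b_ab_a'o}$, where $o\in O\cup\{b_a,b_a'\}$. Given
$(Y_o)_{o\in O}$, these $|Z_1|$ requirements are independent. By (S2), each has
probability at most $C(n\eta^2+2\eta^{3/2})$. There are $\tau^2$ choices for each
pair, and
$$
\tau^2\,C(n\eta^2+2\eta^{3/2})\le2\Lambda C\,(1/H+2\sqrt\eta)\le(\gamma/2)^3
$$
once $H$ and $n$ are large. Summing over $Z_1$, we find that the $z$ chords are all
spoiled with probability at most $2^z(\gamma/2)^z=\gamma^z$.

{\bf Step 3.} Let $|Z_0|=z\ge1$. If $Z_0\subset Z$, then at least half of the
chords of $Z_0$ are empty, or at least half are spoiled. This has probability at
most $2\cdot2^z\gamma^{z/2}=2\cdot16^{-z}\le8^{-z}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.3}]
Put $M=225r^2d^2$, and let $D$ be the concatenation of $4k$ copies of $E[2M]$. It
has $1800\,kr^3d^2$ chords, so Theorem \ref{thm.5} applies when $c\le\kappa/1800$.
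Call a copy \emph{bad} if one of its bundles has at least $M$ chords in $Z$. By
Theorem \ref{thm.5}(a), the probability that at least $2k$ copies are bad is at
most
$$
2^{4k}\bigl(r\,4^M8^{-M}\bigr)^{2k}=(4r\,2^{-M})^{2k}\le e^{-k}.
$$
Otherwise $D-Z$ contains the concatenation of $2k$ copies of $E[M]$. Condition on
$\cG$ and on the resolutions of all the other double points. By Theorem
\ref{thm.4}, the invariants take the prescribed values with conditional probability
at most $(2e/15)^k\le e^{-k}$.
\end{proof}

\section{Verifying the axioms}
\label{sec.models}

\subsection{Petal and grid diagrams}

In model (P), let $Y_b=z_b$, and let arc $b$ be the $b$-th strand with the
following connecting arc. Divide $[0,1]$ into \emph{cells} of length $\eta$. Let
$\cH_{bb'}$ say that $z_b$ and $z_{b'}$ lie in the same cell. For
$o\notin\{b,b'\}$, let $\cS_{bb'o}$ say that $z_o$ lies in the cell of $z_b$, and
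let it be empty otherwise. Then (S1) and (S2) are immediate.

For (S3), condition on the cells of all the heights, and on the exact heights
outside the selected pairs. The connecting arcs lie over disjoint arcs of the unit
circle, so the curve meets itself only when two heights coincide. In that case the
two strands cross transversally on the axis. For the selected pairs, the signs of
$z_b-z_{b'}$ are independent and fair, and they determine the resolutions.

In model (G), let $m=\lfloor n/2\rfloor$. The variable $Y_b$ consists of $z_i$ and
$\phi_i$ for $i=2b-1,2b$, and arc $b$ consists of the corresponding semicircles. If
$n$ is odd, add $i=n$ to $Y_m$ and to arc $m$. Divide the circle of angles into
cells of measure $\eta$. Let $\cH_{bb'}$ say that $\phi_{2b-1}$ and $\phi_{2b'-1}$
lie in the same cell, and that $\{z_{2b-1},z_{2b}\}$ and $\{z_{2b'-1},z_{2b'}\}$
interlace on the axis. This event has probability $\eta/3$. Let $\cS_{bb'o}$ say
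that an angle of $Y_o$, other than these two, lies in the cell of $\phi_{2b-1}$.
Again (S1) and (S2) are immediate.

Two interlacing semicircles in a common half-plane cross exactly once,
transversally. So (S3) follows as before, after conditioning on all the $z_i$, on
the cells of all the angles, and on the exact values of the unselected angles.

\subsection{Bridges}

We treat (U) and (E) together. For $x\in B$, let $T(x,dy)$ be the uniform
probability measure on $B$ in model (U). In model (E), let it be the restriction to
the interior of $B$ of the uniform probability measure on the unit sphere around
$x$. In both cases the polygon has weight $\prod_iT(X_i,dX_{i+1})$.

\begin{lemma}
\label{lem.mix}
There is $L$ such that, for every $\ell\ge L$, the kernel $T^\ell$ has a density
$t_\ell(x,y)$ that is bounded above and below on $B\times B$ by positive constants
depending on $\ell$.
\end{lemma}

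\begin{proof}
Only (E) needs an argument. Two unconfined steps have density $1/(8\pi|x-y|)$ for
$0<|x-y|<2$. By Newton's theorem on the potential of a sphere, three or more steps
have density at most $1/(8\pi)$. This gives the upper bound.

The density $t_2(x,y)$ is $1/(8\pi|x-y|)$ times the fraction of the circle of
possible midpoints that lies in the interior of $B$. We set it to $0$ unless
$0<|x-y|<2$. It is symmetric and lower semicontinuous, and by Fatou's lemma so is
every $t_{2j}$.

By our assumption on $B$, every point of $B$ is at unit distance from an interior
point. Applying this twice, we find for each $x$ a point $y$ with $t_2(x,y)>0$. By
semicontinuity, $t_4(x',x'')>0$ for $x',x''$ near $x$. By compactness, $t_4>0$ on
all pairs closer than a fixed distance. Since $B$ is convex, $t_L>0$ everywhere for
some multiple $L$ of $4$, and by semicontinuity $t_L$ has a positive minimum. The
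same is true of $T(x,B)$, which gives the lower bound for $\ell>L$.
\end{proof}

A \emph{bridge} is a path with $\ell$ edges and the above weight, conditioned on
its endpoints. All our bridges will have bounded length. Lemma \ref{lem.mix} has
two consequences for them.
\begin{itemize}
\item[(B1)] A subpath $p_0,p_1,\dots$ that is at least $L$ steps away from both
ends has a density between $c$ and $C$ with respect to
$dp_0\,T(p_0,dp_1)\,T(p_1,dp_2)\cdots$.
\item[(B2)] The first $j\le\ell-L$ steps from either end $p$ have a density at most
$C$ with respect to $T(p,dp_1)\cdots T(p_{j-1},dp_j)$.
\end{itemize}

\begin{lemma}
\label{lem.near}
For every $p\in B$, every segment $f$ and every $\delta>0$,
$$
T\bigl(p,\{y:\dist(y,f)\le\delta\}\bigr)\le C\delta,\qquad
T\bigl(p,\{y:\dist([p,y],f)\le\delta\}\bigr)\le\frac{C\delta}{\dist(p,f)}.
$$
Moreover, an edge of a subpath as in {\rm(B1)} comes within $\delta$ of $f$ with
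probability at most $C\delta$.
\end{lemma}

\begin{proof}
In both models, a slab of width $\delta$ has $T(p,\cdot)$-measure at most
$C\delta$. This gives the first bound. For the second, we may assume that
$\delta<\dist(p,f)/2$. Let $\Pi$ be a plane containing $p$ and $f$. Some point of
$[p,y]$ is within $\delta$ of $\Pi$ and at least $\dist(p,f)/2$ away from $p$. So
$y$ is within $2\delta\,\mathrm{diam}(B)/\dist(p,f)$ of $\Pi$, and the slab bound
applies again. The last assertion follows by integrating the second bound over $p$,
since the inverse distance to a line has uniformly bounded integral over $B$.
\end{proof}

\subsection{Confined polygons}

Cut the polygon into $m$ arcs, each with between $4L+5$ and $8L+10$ edges. The
auxiliary data are the endpoints of these arcs, which we call the \emph{skeleton}.
Given the skeleton, the arcs are independent bridges.

In each arc, fix four consecutive vertices $p_0,p_1,p_2,p_3$ that are at least
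$2L+1$ steps away from both ends. We call $p_1$ the \emph{mobile} vertex, the edges
$[p_0,p_1]$ and $[p_1,p_2]$ the \emph{hinge}, and $[p_2,p_3]$ the \emph{target}.

The \emph{track} of $p_1$ is the vertical line through it in model (U). In model
(E) it is the circle that $p_1$ describes by rotation around the line $p_0p_2$.
Parametrize the track by height, respectively by angle divided by $2\pi$. Given the
track and all other vertices, $p_1$ is uniform on the part of its track inside $B$.

Divide the track into \emph{cells} of parameter length $\eta$, with the division
points shifted by an independent uniform amount. A cell has diameter at most
$7\eta$. Let $Y_b$ consist of arc $b$ and its shift. The \emph{sweep} of an edge is
the union of its positions as the mobile vertices range over the cells that contain
them. An edge outside the hinges is its own sweep.

For $b<b'$, let $p_0,p_1,p_2$ refer to arc $b$, and let $[q_0,q_1]$ be the target
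of arc $b'$. Take the origin at the center of the unit ball in $B$, and consider
the configuration
$$
p_0=(0,\tfrac{\sqrt3}2,0),\quad p_1=(\tfrac12,0,0),\quad p_2=(-\tfrac12,0,0),\quad
q_0=(0,-\tfrac12,0),\quad q_1=(0,\tfrac12,0).
$$
Its three edges have unit length. The edges $[p_1,p_2]$ and $[q_0,q_1]$ cross at
their midpoints, and there is no other contact between the hinge and the target.
The track of $p_1$ is transverse to the plane of the configuration. Fix a
neighborhood $U$ of this configuration in $(\BR^3)^5$, so small that the
transversality persists, that all five points stay away from $\partial B$, and that
disjoint vertices and edges stay a distance at least $c$ apart.

\begin{itemize}
\item
$\cH_{bb'}$ is the event that there is a point $x$ in the middle third of the cell
of $p_1$, at parameter distance less than $\eta/3$ from $p_1$, such that
$(p_0,x,p_2,q_0,q_1)\in U$ and $[x,p_2]$ meets $[q_0,q_1]$.
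\item
$\cS_{bb'o}$ is the event that the sweep of a hinge edge $f$ of arc $b$ meets the
sweep of an edge $f'$ of arc $o$. Here $f'$ is neither equal nor adjacent to $f$,
and the pair $(f,f')=([p_1,p_2],[q_0,q_1])$ is excluded.
\end{itemize}
On $\cH_{bb'}$, and for large $n$, the cell lies inside $B$ and
$\det(x-p_2,q_0-p_2,q_1-p_2)$ is strictly monotone along it. So $x$ is the only
position in the cell where the two edges meet, and moving through it changes a
crossing.

{\bf Axiom (S1).} On $\cH_{bb'}$, the edges $[p_1,p_2]$ and $[q_0,q_1]$ are within
$7\eta$ of each other. Lemma \ref{lem.near} gives both upper bounds. By (B1), with
probability at least $c$ the points $p_0,p_2,q_0,q_1$ and the track are so close to
their values in the above configuration that the track contains a point $x$ with
$(p_0,x,p_2,q_0,q_1)\in U$ at which the edges meet. Given these data, $x$ is in the
middle third of its cell with probability $1/3$. Independently, $p_1$ is within
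$\eta/3$ of $x$ with probability at least $c\eta$. This gives the lower bound.

{\bf Axiom (S2).} Edges whose sweeps meet are within $14\eta$ of each other. Let
$o\notin\{b,b'\}$. Given $Y_o$, the hinge of $b$ comes within $14\eta$ of arc $o$
with probability at most $C\eta$, by Lemma \ref{lem.near}. Given also $Y_b$, the
event $\cH_{bb'}$ has probability at most $C\eta$. This proves the first bound.

Now let $o\in\{b,b'\}$. In the same way, the probability that $\cH_{bb'}$ occurs
and the hinge comes within $\sqrt\eta$ of an endpoint of arc $b$ or $b'$ is at most
$C\eta^{3/2}$. We discard this event. Condition on the hinge of $b$, its shift, and
the target of $b'$, and assume $\cH_{bb'}$. It suffices to show that $\cS_{bb'o}$
has conditional probability at most $C\sqrt\eta$.

The target stays away from $[p_0,p_1]$ by the choice of $U$. The remaining edges of
arcs $b$ and $b'$ form four bridges, each with at least $2L+1$ edges. Let $f$ be a
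hinge edge, and let $f'$ be an edge of one of these bridges that is not adjacent to
$f$. Say that $f'$ is the $j$-th edge from the nearer end $p$ of its bridge, so
that (B2) applies. If $j=1$, then $p$ is a skeleton point, or one of
$p_0,p_2,q_0,q_1$ that is not a vertex of $f$. In either case
$\dist(p,f)\ge\sqrt\eta$. If $j>1$, then by the first bound of Lemma \ref{lem.near}
the initial vertex of $f'$ is at least $\sqrt\eta$ away from $f$, except with
probability $C\sqrt\eta$. The second bound of that lemma now shows that
$\dist(f,f')\le14\eta$ has probability at most $C\sqrt\eta$. There are boundedly
many pairs $(f,f')$, so (S2) follows.

{\bf Axiom (S3).} Let $\cF$ be generated by the vertices that are not mobile, the
tracks, the shifts, and the cells that contain the mobile vertices. The events
$\cS_{bb'o}$ are $\cF$-measurable. Given $\cF$, the mobile vertices are independent
and uniform on the parts of their cells inside $B$, and $\cH_{bb'}$ depends only on
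the mobile vertex of arc $b$. So the mobile vertices remain independent when we
also condition on the outcomes of all the $\cH_{bb'}$.

If $(b,b')$ is clean, the sweep of the hinge of $b$ meets no other nonadjacent
target. Hence the only information gained about its mobile vertex is that it lies
within $\eta/3$ of the point $x$. This interval is contained in the cell and is
symmetric about $x$, so the vertex lies on either side of $x$ with probability
$1/2$.

Finally, condition on the mobile vertices of all arcs other than the first members
of the selected pairs. Almost surely, nonadjacent fixed edges are disjoint. Let the
remaining vertices range over their cells. By cleanness, two nonadjacent edges meet
only when one of these vertices is at its point $x$, and this creates one
transverse double point between arcs $b$ and $b'$. Adjacent edges cannot overlap,
since an overlap forces two edges separated by a single edge to meet. Placing every
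selected vertex at its point $x$ therefore gives a singular knot, of which $K_n$ is
a uniformly random resolution.

All four models are thus switchable. This completes the proof of Theorem
\ref{thm.3}, and hence of Theorems \ref{thm.1} and \ref{thm.2}. \qed

\section{Proof of the corollaries}
\label{sec.cor}

The first assertion of Corollary \ref{cor.1} is Theorem \ref{thm.1} for the unknot.
By Welsh \cite{We}, there are at most $C^N$ knot types with crossing number at most
$N$, for $N\ge1$. Add up the bound of Theorem \ref{thm.1} over these types, with
$N$ a sufficiently small multiple of $\sqrt n/(\log n)^{16}$. This gives the second
assertion.

For Corollary \ref{cor.2}, recall that $J$ does not depend on the orientation of
the knot, and that taking the mirror image replaces $h$ by $-h$. So if a knot is
isotopic to its mirror image, then $v_{i,j}$ vanishes on it for all odd $i$. For
large $d$, Lemma \ref{lem.jones}(c) provides between $d^2/16$ and $d^2$ invariants
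of odd order at most $d$ that are independent on $X$. Apply Theorem \ref{thm.3} to
them, with $d$ a small multiple of $n^{1/8}$ and all $\alpha_s=0$. \qed

\end{document}
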